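# Rainbow paths of length d − 1 in regular digraphs with d colours

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $d$, every $d$-regular digraph properly coloured with $d$ colours contains a rainbow path with $d-1$ arcs. For large $d$ this answers a question of Schrijver and its directed version, due to Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan. Special cases include Graham's rearrangement conjecture for large subsets of arbitrary groups and Montgomery's theorem on transversals in Latin squares. We also prove Alspach's conjecture on distinct nonzero partial sums for all large subsets of abelian groups.

## 1. Introduction

Digraphs have no loops or parallel arcs, but opposite arcs are allowed. Paths are directed, and their length is their number of arcs. An arc colouring is *proper* if arcs with a common tail or a common head have different colours. A path or walk is *rainbow* if its arcs have different colours.

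**Problem.** Suppose that all in-degrees and out-degrees of $D$ equal $d$, and that $D$ is properly coloured with $d$ colours. Must $D$ contain a rainbow path of length $d-1$?

Schrijver asked this for undirected graphs, and Bucić, Frederickson, Müyesser, Pokrovskiy and Yepremyan [5] asked it for digraphs. We use the formulation in [9, 10]. For the Cayley digraph of a set $S$ of nonidentity elements of a group, the Problem asks for an ordering of $S$ with distinct nonempty partial products. In $\mathbb Z_p$ this is Graham's conjecture of 1971.

The best previous results are as follows.

* **General digraphs.** Rainbow paths of length $d-o(d)$ were found in graphs in [5], and in digraphs by Wilson [16]. Schrijver settled graphs with $d\le10$ (see [16]).
* **Cayley digraphs.** Pham and Sauermann [15], together with [3] and earlier work, settled $\mathbb Z_p$ for large $p$. For large $d$, Kuang and Wang [9] and Nguyen, Tran and Vu [14] settled finite abelian groups. Kuang and Wang [10] then settled all finite groups, using a structure theorem for groups of slow growth.
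* **Complete digraphs.** Bowtell, Montgomery, Müyesser and Pokrovskiy [4] settled the case of $d+1$ vertices for large $d$, building on Montgomery's work [13] on the Ryser–Brualdi–Stein conjecture.

We solve the Problem for large $d$, with no assumption of symmetry or density.

**Theorem 1.** There is $d_0$ such that, for $d\ge d_0$, every finite or infinite $d$-regular digraph properly coloured with $d$ colours contains a rainbow path of length $d-1$.

The undirected case follows by replacing each edge with two opposite arcs. The length is best possible for every $d\ge2$: in the Cayley digraph of a zero-sum subset of an abelian group, every walk using each colour once is closed.

Theorem 1 contains the main theorems of [9, 10] and extends them to infinite groups. It also gives a new proof of Montgomery's theorem [13] that every large Latin square of order $n$ has a partial transversal of size $n-1$. To see this, permute the columns to make the diagonal constant, apply Theorem 1 to the other cells, and add the diagonal cell of the missed vertex.

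In abelian groups our proof gives more.

**Theorem 2.** Let $S$ be a set of $d\ge d_0$ nonzero elements of an abelian group. Then $S$ has an ordering whose partial sums $p_0=0,p_1,\dots,p_d$ are distinct, except that $p_d=p_0$ when $S$ has sum zero.

For large sets, this is Alspach's conjecture in its strong sequenceability form [2]. The main theorems of [9, 14] allow an intermediate partial sum to vanish. To my knowledge the strong form was known only in special cases, such as $|S|\le20$ [6] and sets of large additive dimension [9].

We do not treat small $d$, or colourings with more than $d$ colours.

**Method.** There are two cases.

If no $d$ vertices span an almost complete digraph, we grow two half-paths by a weighted random process (Section 3). Each half uses up a uniformly random set of colours, so the two halves can be given complementary sets. Like [10, Lemma 2.1], we compare two orderings through their sets of initial letters.

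Otherwise we use absorption in the almost complete part (Section 4). Switchers, distributive absorption and the special role of one colour class come from Montgomery [12, 13]. Trading two leftover colours for one comes from [3]. We make our switchers robust by Janzer's method of counting closed walks [8], whose results were also used to build gadgets in [4].

## 2. Tools

An *element* is a vertex or a colour, and $[r]=\{1,\dots,r\}$. Other notation is local to each section. We use Chernoff's bound and the following results.

**(T1) Azuma's inequality.** Let $(X_i)$ be a martingale with $|X_i-X_{i-1}|\le c_i$, where $c_i$ is determined before step $i$ and always $\sum c_i^2\le s$. Then $\Pr(\max_i|X_i-X_0|\ge t)\le2e^{-t^2/(2s)}$.

**(T2) Molloy and Reed [11].** Suppose a 3-uniform hypergraph has maximum degree at most $\Delta$, and any two edges share at most one vertex. Then its edges can be partitioned into $\Delta+O(\Delta^{2/3}\log^4\Delta)$ matchings.

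**(T3) Montgomery [12, Lemma 10.7].** For large $h$ there is a bipartite graph of maximum degree at most 100, with classes $N$ and $Y_0\sqcup Y_1$, where $|N|=3h$ and $|Y_0|=|Y_1|=2h$, with the following property. For every $h$-set $Y'\subseteq Y_1$ there is a perfect matching between $N$ and $Y_0\cup Y'$.

**(T4) Drisko [7], Aharoni and Berger [1].** Given $2s-1$ matchings of size $s$ in a bipartite graph, there is a matching of size $s$ whose edges come from different members of the family.

## 3. Digraphs with no almost complete part

Let $D$ be as in Theorem 1, with vertex set $V$ and colour set $C$. Each colour $c$ defines a permutation $x\mapsto xc$ of $V$, and $xc\ne xc'$ when $c\ne c'$. Hence:

> $(*)$ If a walk starts at a given vertex and follows a word of colours, then changing one letter changes its last vertex.

Call $D$ *$\gamma$-sparse* if every set of $d$ vertices spans at most $(1-\gamma)d^2$ arcs.

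**Theorem A.** Fix $0<\gamma<1$ and let $d$ be large. Let $v,v'$ be vertices, possibly equal, of a $\gamma$-sparse $D$. Then there are a path starting at $v$ and a path ending at $v'$ with $d-1$ arcs in total, all of different colours. The paths are disjoint, except that they share $v$ if $v=v'$.

**Proposition 3.1.** In this setting let $m\in\{\lfloor d/2\rfloor,\lceil d/2\rceil\}$, and let $R$ be a uniformly random $m$-subset of $C$. Independently, let $U$ contain each vertex of $V\setminus\{v,v'\}$ independently with probability $1/2$. Let $\lambda$ be the maximum length of a rainbow path from $v$ with colours in $R$ and all other vertices in $U$.

1. For each fixed $\eta>0$ and all large $d$, $\Pr(\lambda\ge m-1)\ge1-\eta$.
2. There is $\kappa=\kappa(\gamma)>0$ such that $\Pr(\lambda=m)\ge\kappa$ for all large $d$.

To deduce Theorem A, apply part 2 to $D,v,R,U$. Apply part 1, with $\eta=\kappa/2$, to the reverse of $D$, the vertex $v'$, and the sets $C\setminus R$ and $V\setminus(U\cup\{v,v'\})$. With positive probability both paths exist.

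We now prove the proposition. Put
$$\sigma=\gamma/32,\qquad M=1/\sigma,\qquad K=5M^4e^{M^2}.$$
Choose an integer $k$ large in terms of $\gamma,\eta$, then an integer $b$ large in terms of all these, and put $L=b+k$. Implicit constants may depend on these parameters. Distances are measured in the underlying undirected graph.

### 3.1 The process

Fix a starting vertex and a list $\mathbf q=(q_1,\dots,q_j)$ of $j\le k$ colours. For a tuple $\mathbf a=(a_1,\dots,a_b)$ of distinct colours, form a word from $a_1\cdots a_{b-1}$ by inserting each $q_i$ directly after $a_{i+1}$. Note that $a_b$ is omitted. Let $x_1,\dots,x_\ell$ be the vertices reached after the successive letters, and let $X(\mathbf a)$ be their set.

The *support* of a position in the word is the set of indices of the $a$-letters read up to and including it. Each $[r]$, for $1\le r<b$, is the support of one or two positions. If there are two, their vertices are joined by an arc with colour in $\mathbf q$, and so are distinct.

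Generate $R$ as the first $m$ terms of a uniformly random ordering of $C$. To *draw* a colour is to reveal the next term. We maintain a path from $v$, the set $A$ of undrawn colours, and a queue $Q$ of drawn colours not on the path. Always $|A|\ge d/3$.

Every element also has a weight. A colour has weight $d/|A|$ if it is in $A$, and $0$ otherwise. Vertex weights start at $1$. For a set $F$ of elements write $w(F)=\prod_{e\in F}w(e)$.

Start with the one-vertex path $v$, and draw $m\bmod b$ colours into $Q$. Then play $\lfloor m/b\rfloor$ rounds. A round in which the path ends at $y$ has three steps.

1. For each unrevealed vertex $z$ within distance $L$ of $y$, in turn, reveal whether $z\in U$. Set $w(z)=2$ if so, and $w(z)=0$ otherwise.
2. Let $\mathbf q$ be the first $\min(k,|Q|)$ colours of $Q$, and start all walks at $y$. Put $W(\mathbf a)=w(X(\mathbf a))$ if $x_1,\dots,x_\ell$ are distinct, and $W(\mathbf a)=0$ otherwise. Draw a set $S$ of $b$ colours, and let $Z$ be the average of $W$ over the orderings of $S$.
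   * If $Z<1-\sigma$, the round *fails*. Append $S$ to $Q$.
   * Otherwise choose an ordering $\mathbf a$ of $S$ with probability proportional to $W(\mathbf a)$. Extend the path by $x_1,\dots,x_\ell$, remove $\mathbf q$ from $Q$, and append $a_b$ to $Q$.
3. Let $h(z)$ be the probability, given the history before step 2, that step 2 adds $z$ to the path. If $z$ was added, set $w(z)=0$. Otherwise divide $w(z)$ by $1-h(z)$.

At step 2, path vertices and nearby vertices outside $U$ have weight zero. So we always have a rainbow path of the required kind. Given the history before step 2,
$$\Pr(\mathbf a\text{ is chosen})\le\frac{W(\mathbf a)}{(1-\sigma)\,|A|(|A|-1)\cdots(|A|-b+1)}.\tag{1}$$

### 3.2 Tests

For each vertex $x$ we track the following functions of the weights, called the *tests at $x$*.

**(a)** The sum $d^{-1}\sum_{a\in C}w(a)w(xa)$ and, for each $q\in C$, the sum $d^{-1}\sum_{a\in C}w(a)w(xa)w(xaq)$.

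**(b)** For each list $\mathbf q$ and each permutation $\pi$ of $[b]$, the sum
$$d^{-b}\sum_{\mathbf a}w(\{a_1,\dots,a_b\})\,w\big(X(\mathbf a)\cup X(\mathbf a^\pi)\big).$$
Here walks start at $x$, and $\mathbf a^\pi=(a_{\pi(1)},\dots,a_{\pi(b)})$.

**(c)** For each $u$ within distance 3 of $x$, the sum
$$g(u,x)=\sum_{i=2}^3d^{1-i}\sum_\omega w(F_\omega).$$
Here $\omega$ runs over the rainbow walks of length $i$ from $u$ to $x$, and $F_\omega$ is the set of colours and inner vertices of $\omega$.

There are $d^{O(1)}$ tests at $x$, and they involve only vertices within distance $L$ of $x$. By $(*)$, each has the form $f=\sum_F\mu(F)w(F)$, where $\mu\ge0$, the sets $F$ have bounded size, and
$$\sum_F\mu(F)=O(1),\qquad \mu_e:=\sum_{F\ni e}\mu(F)=O(1/d)\quad\text{for every element }e.\tag{2}$$

*Activate* $x$ and its tests at the start of the first round in which $y$ is within distance $2L$ of $x$. At that moment all vertices in these tests still have weight 1. Thus tests (a) and (b) have initial value $1-O(1/d)$. If $|A|=\alpha d$ at activation, then initially
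$$g(u,x)\le\min\{2/\alpha,\ (2-\gamma)/\alpha^3\}.\tag{3}$$
The first bound holds because at most $|A|^{i-1}$ walks of length $i$ from $u$ to $x$ have all colours in $A$. For the second, let $n_i$ count all walks of length $i$ from $u$ to $x$. Exactly $d-n_2$ in-neighbours of $x$ lie outside the out-neighbourhood of $u$. Sparseness of that out-neighbourhood gives $n_3\le(1-\gamma)d^2+d(d-n_2)$. Hence $n_2/d+n_3/d^2\le2-\gamma$.

*Abort* the process as soon as one of the following happens:

* **(A1)** an active test differs from its initial value by more than $d^{-1/3}$;
* **(A2)** $\lceil\sqrt d\rceil$ consecutive rounds have failed;
* **(A3)** some weight exceeds $M$.

**Lemma 3.2.** The probability of (A1) is $o(1)$.

*Proof.* Follow one test $f$, conditioning on the history at its activation. Revealing a vertex $z$ changes $f$ by $O(\mu_z)$, and the change has mean zero unless $z\in\{v,v'\}$. By (2), $\sum_z\mu_z^2=O(1/d)$.

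Treat steps 2 and 3 as one step. By (1), each tuple is chosen with probability $O(d^{-b})$. So $h(z)=O(1/d)$ by $(*)$, and also $\sum_zh(z)\le L$. The absolute changes of all weights therefore sum to $O(1)$, and $f$ changes by $O(1/d)$.

To bound the mean change, call an element *hit* if it is a vertex added, or a colour drawn, in this step. Put $h(c)=b/|A|$ for $c\in A$. Every positive weight becomes zero if its element is hit, and is otherwise divided by $1-h$. Let $h(e,e')$ be the probability that both $e$ and $e'$ are hit. By the Bonferroni inequalities, the mean change of $w(F)$ is
$$O\Big(d^{-2}+\sum_{\{e,e'\}\subseteq F,\ e\ne e'}h(e,e')\Big).$$

We claim that $h(e,e')=O(d^{-2})$ unless the pair is $\{c,yc\}$, or $\{z,zq\}$ with $q$ in $\mathbf q$. For two colours this is clear. Prescribing the vertices at two positions with different supports leaves $O(d^{b-2})$ tuples, by $(*)$. The same holds for prescribing $a_i$ and $x_j$, unless position $j$ has support $\{i\}$, which forces $i=j=1$. This proves the claim. The exceptional pairs have $h(e,e')=O(1/d)$.

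A fixed pair is exceptional only while $y$ is one particular vertex, or while $\mathbf q$ contains one particular colour. Such rounds are consecutive, and all but the last of them fail. By (A2) there are $O(\sqrt d)$ of them. Hence the absolute values of the mean changes of $f$ sum to $O(d^{-1/2})$ over the whole process.

By (T1), $f$ causes (A1) with probability $\exp(-\Omega(d^{1/3}))$. Each of the at most $d$ rounds activates $d^{O(1)}$ tests, so a union bound finishes the proof. ∎

**Lemma 3.3.** Given any history that reaches step 2, the round fails with probability at most $K/b$.

*Proof.* Let $\mathbf a$ be a uniformly random tuple of distinct colours of $A$, and fix $\pi$. Consider the walks of $\mathbf a$ and $\mathbf a^\pi$. The supports in the second walk are the sets $\pi([r])$. By $(*)$, two positions with different supports, in the same walk or in different walks, give the same vertex with probability $O(1/d)$.

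Test (b) at $y$ gives $\mathbb E\,w(X(\mathbf a)\cup X(\mathbf a^\pi))=1+o(1)$. Let $N(\pi)$ count the $r\in[b-1]$ with $\pi([r])=[r]$. With probability $1-O(1/d)$, neither walk repeats a vertex among $x_1,\dots,x_\ell$, and $|X(\mathbf a)\cap X(\mathbf a^\pi)|\le2N(\pi)$. Therefore
$$\mathbb EZ=1+o(1),\qquad \mathbb E\,W(\mathbf a)W(\mathbf a^\pi)\le M^{2N(\pi)}+o(1).$$

Now let $\pi$ be uniform and put $t=M^2$. Any $j$ given initial segments are all preserved with probability at most $(b-j)!/b!$. So, for every $b$,
$$\mathbb E\,t^N\le\sum_jt^j\binom{b-1}j\frac{(b-j)!}{b!}\le e^t.$$
Sum over the least preserved segment $[r]$, and apply this bound to the permutation of the remaining points. This gives
$$\mathbb E\,t^N\le1+te^t\sum_{r=1}^{b-1}\binom br^{-1}\le1+\frac{4te^t}b.$$
Thus $\operatorname{Var}Z\le4M^2e^{M^2}/b+o(1)$, and Chebyshev's inequality applies. ∎

In particular, (A2) has probability $o(1)$.

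**Lemma 3.4.** (A3) never occurs.

*Proof.* Colour weights are at most 3. Fix a vertex $z$, let $|A|=\alpha d$ at its activation, and put $\beta=\min\{1/\alpha,(1-\gamma/2)/\alpha^3\}$. We claim that in every round from then on,
$$h(z)\le w(z)\,\frac{1+o(1)}{1-\sigma}\cdot\frac{\beta b+3M(2k+3)}d.\tag{4}$$

By (1), it suffices to bound $\sum_j\mathbb E[W(\mathbf a)\mathbf 1_{x_j=z}]$. Here the $a_i$ are independent and uniform in the current set $A$, and $W=0$ if two of them coincide.

Cut the word into pieces, each consisting of an $a$-letter and the $q$-letter after it, if there is one. Every possible starting vertex of a piece is active. By tests (a), the product of the weights of the vertices reached by a piece has mean $1+o(1)$, given its starting vertex. We average out the pieces from last to first.

For any position $j$, the piece containing $j$, with the condition $x_j=z$, contributes at most $Mw(z)/|A|\le3Mw(z)/d$. We use this for the first $2k+2$ positions and possibly the last position.

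Group the other positions into at most $b/2$ pairs $(j+2,j+3)$ with $j\ge2k+1$. No $q$-letter occurs after position $2k+1$. Given $x_j=u$, the walks reaching $z$ in the next two or three steps contribute at most $w(z)g(u,z)/d$ in total. By (3), this is at most $w(z)(2\beta+o(1))/d$. This proves (4).

If $z\in U$, then $1/w(z)=1/2$ when $z$ is revealed. Until $z$ joins the path, each round decreases $1/w(z)$ by $h(z)/w(z)$. At activation, at most $((\alpha-\frac12)d+1)/b$ rounds remain. Moreover,
$$(\alpha-\tfrac12)\beta\le\tfrac12-\gamma/16=\tfrac12-2\sigma.$$
For $\alpha\le1-\gamma/8$ this follows from $\beta\le1/\alpha$. For larger $\alpha$, the left side is at most $\frac12(1-\gamma/2)/(1-\gamma/4)\le\frac12-\gamma/8$.

Since $(\frac12-2\sigma)/(1-\sigma)\le\frac12-\frac32\sigma$ and $b$ is large, the total decrease of $1/w(z)$ is at most $\frac12-\sigma$. So $w(z)\le M$ throughout. ∎

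### 3.3 The last round

Suppose the last round starts with $|Q|>k$. Consider the stretch of rounds before it that begins with the latest round starting with $|Q|\le k$. If there is no such round, begin with the first round.

The stretch begins with $|Q|\le b$. Each failure adds $b$ colours to $Q$, and each success in the stretch shortens $Q$ by $k-1$. So if the stretch has $f$ failures, it has at most $(f+1)b/(k-1)$ successes. Also $f\ge1$, because either its first round fails or it has length $\Omega(d)$.

Thus, for some $f\ge1$, at least $f$ of the $\lfloor5fb/k\rfloor$ rounds before the last one fail. By Lemma 3.3, the probability of this is at most
$$\sum_{f\ge1}\binom{\lfloor5fb/k\rfloor}f(K/b)^f\le\sum_{f\ge1}(5eK/k)^f\le\eta/3.$$
Hence, with probability at least $1-\eta/2$, we reach step 2 of the last round with $|Q|\le k$. If that round succeeds, exactly one colour of $R$ is unused. As $K/b\le\eta/2$, this proves part 1 of Proposition 3.1.

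For part 2, take $\eta=1/2$ and suppose we have reached the same point. Let $\mathbf a$ list the last $b$ colours in the order drawn, and append $a_b$ to its word. By tests (a), the product of the vertex weights along the resulting walk has mean $1+o(1)$. Walks with a repeated vertex contribute $O(1/d)$, and the product is at most $M^L$. So with probability at least $M^{-L}/2$ the walk has distinct vertices of positive weight. It then extends our path to one using all of $R$. This proves Proposition 3.1 and Theorem A. ∎

## 4. Almost complete digraphs

Put $\varepsilon=10^{-7}$. In this section implicit constants are absolute.

**Theorem B.** Let $n$ be large, and let $D$ be a properly coloured digraph with $n$ vertices and $n$ colours. Suppose that all in-degrees, out-degrees and colour class sizes are at least $(1-\varepsilon)n$. Then every vertex $v$ is the start of a rainbow Hamilton path.

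Write $V$ and $C$ for the vertex and colour sets, and $c(x,y)$ for the colour of $x\to y$. An arc $t$ has tail $t^-$ and head $t^+$. During a construction, an element is *new* if it has not been used, reserved or forbidden.

A *link* $x\leadsto y$ is a rainbow path of length 3 from $x$ to $y$ whose inner vertices and colours are new. If $x\ne y$ and all but $o(n)$ elements are new, a link exists. Indeed, there are at least $(1-3\varepsilon)n^2$ walks of length 3 from $x$ to $y$. Only $O(n)$ of them repeat an element, and each element is an inner vertex or colour of $O(n)$ of them.

### 4.1 Robust switchers

A *gadget* is a family of rainbow paths, called its *states*, with the same first vertex, last vertex and vertex set. Let $B,B'$ be disjoint 2-sets of colours. A *$(B,B')$-switcher* is a gadget with two states, whose colour sets are $I\cup B$ and $I\cup B'$, where $I$ is disjoint from $B\cup B'$. Its *interior* consists of its vertices and $I$.

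For an arc $t$ and vertices $x,y$, put
$$B(x,t,y)=\{c(x,t^+),\,c(t^-,y)\}$$
whenever both arcs exist. A *hexagon* is a tuple $(x,t,s,y)$ such that:

* $t$ and $s$ are arcs of the same colour, called the *middle colour*;
* $B(x,t,y)$ and $B(x,s,y)$ are defined;
* the six vertices are distinct, and so are the five colours.

Adding links $t^+\leadsto s^-$ and $s^+\leadsto t^-$ to a hexagon gives a $(B(x,t,y),B(x,s,y))$-switcher. Its states are
$$x\to t^+\leadsto s^-\to s^+\leadsto t^-\to y,\qquad x\to s^+\leadsto t^-\to t^+\leadsto s^-\to y.\tag{5}$$

We need to make the same switch without using the hexagon's vertices or middle colour. Call the hexagon *robust* if, for every set $Z$ of at most $n^{0.997}$ elements, there is a $(B(x,t,y),B(x,s,y))$-switcher whose interior avoids $Z$ and has at most $10^5$ elements.

**Lemma 4.1.** Fewer than $\varepsilon n^5$ hexagons are not robust.

*Proof.* Suppose otherwise. For each non-robust hexagon $e$, fix a set $Z_e$ witnessing this. We may assume that $Z_e$ contains none of the four switched colours.

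Form a bipartite multigraph whose two classes of nodes are copies of $C\times C$. Each non-robust hexagon $(x,t,s,y)$ is an edge joining the left node $(c(x,t^+),c(x,s^+))$ to the right node $(c(t^-,y),c(s^-,y))$. The *label* of a node is its set of two colours. The *label* of an edge consists of its six vertices and its middle colour.

An edge at a given node is determined by $x$, the middle colour and $y$. So the maximum degree is at most $n^3$. Prescribing an element in a given place of the edge's label, or of its other node's label, determines one of these three parameters from the others. Hence:

> $(\dagger)$ For each node and each element, $O(n^2)$ edges at that node have the element in their label or in the label of their other node.

Let $j=1000$, and consider closed walks $u_0e_1u_1\cdots e_{2j}u_{2j}$, where $u_{2j}=u_0$. Such a walk has $4j$ cyclically ordered terms. A *conflict* is an ordered pair of terms in different positions such that the label of the first meets the label of the second, or meets $Z_e$ if the second is an edge $e$.

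Adjacent terms never conflict. So after a rotation or reflection, any conflict has first term $u_0$ or $e_1$, and second term in $P=u_1e_2\cdots u_{j+1}$. Given $P$, by $(\dagger)$ at most $\theta=O(n^{2.997})$ edges $e_1$ create such a conflict.

Let $A$ be the adjacency matrix, and put $T_i=\operatorname{tr}A^i$. Summing over conflicting pairs $(P,e_1)$, Cauchy–Schwarz bounds the number of closed walks with a conflict in this position by
$$\sum A^{j-1}(u_0,u_{j+1})\le\Big(\sum A^j(u_1,u_{j+1})\Big)^{1/2}\Big(\sum\frac{A^{j-1}(u_0,u_{j+1})^2}{A^j(u_1,u_{j+1})}\Big)^{1/2}\le(\theta T_{2j})^{1/2}(n^3T_{2j-2})^{1/2}.$$
The largest eigenvalue of $A$ is at least the average degree, which is at least $\varepsilon n^3$. By Hölder's inequality,
$$T_{2j-2}\le(2n^2)^{1/j}T_{2j}^{1-1/j}\le(2n^2)^{1/j}(\varepsilon n^3)^{-2}T_{2j}.$$
So only an $O(n^{-0.0005})$ fraction of closed walks have a conflict. Choose one with none.

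Write $u_i=(a_i,a_i')$. By (5), $e_i$ gives a switcher between $\{a_{i-1},a_i\}$ and $\{a'_{i-1},a'_i\}$. Build these switchers for $1\le i<2j$ and link them in series. Choose all links to avoid $Z_{e_{2j}}$ and all labels of the walk.

Let the odd-numbered switchers use unprimed colours and the even-numbered ones primed colours, or the reverse. Both choices use $a_i$ and $a_i'$ exactly once for $1\le i\le2j-2$. The first also uses $\{a_0,a_{2j-1}\}$, and the second $\{a_0',a'_{2j-1}\}$. This is a switcher for the two colour sets of $e_{2j}$. Its interior avoids $Z_{e_{2j}}$ and has fewer than $48j$ elements, a contradiction. ∎

There are at least $(1-\varepsilon)^3n^4$ triples $(x,t,y)$ for which $B(x,t,y)$ is defined. Group them by $x$, $y$ and the colour of $t$. By Cauchy–Schwarz there are at least $(1-\varepsilon)^6n^5-O(n^4)$ hexagons. So at least $(1-8\varepsilon)n^5$ hexagons are robust.

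Call $t$ *good for $(x,y)$* if $(x,t,s,y)$ is a robust hexagon for at least $2n/3$ arcs $s$. At least $(1-24\varepsilon)n^4$ triples are good. Fix a colour $c_0$ whose arcs occur in at least $(1-24\varepsilon)n^3$ good triples.

A *token* is an arc of colour $c_0$ that avoids $v$ and is good for at least $0.999n^2$ pairs. By averaging, there are at least $0.99n$ tokens. Also fix a pair $(x_0,y_0)$ for which at least $(1-24\varepsilon)n$ arcs of colour $c_0$ are good.

**Lemma 4.2.** Let $t_1,\dots,t_j$ be arcs of colour $c_0$ that are good for $(x,y)$, with the sets $B_i=B(x,t_i,y)$ pairwise disjoint. Let $Z$ be a set of elements with $j+|Z|\le n^{0.996}$. Then there is a gadget with $j$ states in which state $i$ has colour set $I\cup\bigcup_{i'\ne i}B_{i'}$. Its vertices and $I$ form a set of $O(j)$ elements avoiding $Z\cup\bigcup_iB_i$.

We call this gadget a *dispenser* for $B_1,\dots,B_j$.

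*Proof.* For $j=1$, take a single vertex. Otherwise, for each $i<j$, at least $n/3$ arcs $s$ form robust hexagons with both $t_i$ and $t_{i+1}$. Each colour lies in $B(x,s,y)$ for at most two of them. So we can choose such arcs $s_i$ for which the sets
$$B_1,\ B(x,s_1,y),\ B_2,\ \dots,\ B(x,s_{j-1},y),\ B_j$$
are disjoint and the inserted sets avoid $Z$. For each two consecutive sets choose a switcher with new interior, and link these switchers in series. In state $i$, each switcher uses whichever of its two sets is farther from $B_i$ in the list. ∎

### 4.2 Reservoirs

Our path will enter a token $t$ at $t^+$ and leave it at $t^-$. For tokens $t,s$, write $t\cdot c=s$ if $c(t^-,s^+)=c$. For each colour $c$ this defines a partial injection, which is undefined on at most $0.011n$ tokens.

Each token shares a vertex with at most three tokens, including itself. Call a word $c$ or $cc'$ *bad* if, for more than $n/10$ tokens $t$, the token $t\cdot c$ (respectively $t\cdot c\cdot c'$) shares a vertex with $t$. There are at most 30 bad colours. For each $c$, at most 30 words $cc'$ are bad. A word of one or two letters is *admissible* if neither it nor any of its letters is bad.

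Let $\mathcal B$ consist of the ordered pairs $(c(x_0,t^+),c(t^-,y_0))$ that contain no bad colour, where $t$ has colour $c_0$ and is good for $(x_0,y_0)$. Then $|\mathcal B|\ge0.99n$, and each coordinate of a pair determines the other.

We use two kinds of extension.

* A *move* for a vertex $y$ and an admissible word $c_1\cdots c_j$ consists of a pair $(a,b)\in\mathcal B$ and disjoint tokens $t_0,\dots,t_j$ with $c(y,t_0^+)=a$ and $t_i=t_{i-1}\cdot c_i$. For given $y$ and word there are at least $(0.99-0.033-0.3)n\ge n/2$ moves. Each of $a,b,t_0,\dots,t_j$ determines the move.
* A *connector* from $y$ to $z$ is a pair of disjoint tokens $t,s$ such that the arcs $yt^+$, $t^-s^+$, $s^-z$ exist and have distinct colours, none of them bad. For given $y,z$ there are at least $n^2/2$ connectors. Each token or colour occurs in $O(n)$ of them.

Put $p=n^{-0.005}$ and $J_i=20\cdot2^i$, and choose $r$ with $J_r\le np^5<2J_r$. For $0\le i\le r$, prepare $J_i$ empty *boxes at level $i$*. The total number of boxes is $J\le2np^5$.

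**Lemma 4.3.** There are a set $\mathcal F$ of $O(np)$ disjoint tokens, a set $R$ of $O(np^6)$ colours that are not bad, and an assignment of $O(np\log n)$ pairs of $\mathcal B$ to boxes, with the following properties. The assigned pairs are disjoint from each other and from $R$, and:

* **(R1)** For every vertex, admissible word and box at level $i$, there are $\Omega(np^4/J_i)$ moves with their pair in that box and their tokens in $\mathcal F$.
* **(R2)** For all $y,z$ there are $\Omega(np^{20})$ connectors with tokens in $\mathcal F$ and colours in $R$, no two sharing a token or a colour.

*Proof.* Make the following choices independently. Mark each token with probability $p$. Mark each colour that is not bad with probability $p^6$. Put each pair of $\mathcal B$ in at most one box, choosing each box at level $i$ with probability $p/J_i$.

Let $\mathcal F$ consist of the marked tokens that meet no other marked token. Let $R$ consist of the marked colours that lie in no boxed pair. Then simultaneously discard all boxed pairs that share a colour with another boxed pair. The size bounds hold with high probability.

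The outcome for each token, colour or pair depends on $O(1)$ choices, and each choice affects $O(1)$ outcomes. So for any one instance of (R1) or (R2), we can greedily select in advance $\Omega(n)$ moves or connectors that depend on disjoint sets of choices. Each selected move qualifies with probability $\Omega(p^4/J_i)$, and each connector with probability $\Omega(p^{20})$. The expected numbers are $\Omega(n^{0.005})$. Chernoff's bound and a union bound over the $n^{O(1)}$ instances finish the proof. ∎

### 4.3 The absorbing path

Put
$$k=2J+|R|-1,\qquad h=|\mathcal F|-k.$$
By (R1) at level 0, $|\mathcal F|=\Omega(np^4)$, so $k=o(h)$. Take the graph of (T3), and delete $h-k$ vertices of $Y_1$. Identify the rest of $Y_1$ with $\mathcal F$. Identify $Y_0$ with $2h$ further tokens, chosen so that all $3h+k$ tokens are disjoint. After any $k$ members of $\mathcal F$ are removed, $N$ has a perfect matching to the remaining tokens.

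Reserve $v$, the vertices of these tokens, $R$, the boxed colours and the bad colours. Then build the following objects, taking every additional element to be new.

1. For each of the $3h+k$ tokens $t$, build a link $t^+\leadsto t^-$. To *visit* $t$ is to traverse this link.
2. For each vertex of $N$, with neighbours $t_1,\dots,t_j$, build a *selector* as follows. Since $j\le100$, all the $t_i$ are good for at least $0.9n^2$ common pairs $(x,y)$. For all but $o(n^2)$ of these pairs, $x$, $y$ and the $2j$ colours of the sets $B(x,t_i,y)$ are distinct and new. Choose such a pair, build a dispenser for these sets, and link $y$ to its first vertex.

   In state $i$, the selector starts at $x$, visits $t_i$, goes to $y$, and continues through the dispenser omitting $B(x,t_i,y)$. Apart from the link of the visited token, all states use the same vertices and colours.
3. For each box, build a dispenser for its pairs. Every box is nonempty by (R1).
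4. For each bad colour, choose an arc of that colour.

Link $v$, the selectors, the dispensers from item 3 and the arcs from item 4 in series. The construction involves $O(np\log n)=o(n^{0.996})$ elements, so links exist and Lemma 4.2 applies throughout.

Let $V_0$ and $C_0$ be the sets of vertices and colours used or reserved, excluding $R$, and let $v_1$ be the last vertex of the series. Setting the selectors according to a matching from (T3) gives the following property.

> **(P)** Choose any $k$ tokens from $\mathcal F$ and any one pair from each box. Then there is a rainbow path from $v$ to $v_1$ that uses exactly the elements of $V_0\cup C_0$ outside the chosen pairs and the links of the chosen tokens.

A link has four vertices and three colours. Counting the arcs of the path in (P) gives $|V_0|-4k-1=|C_0|-3k-2J$. Hence $|V_0|=|C_0|+|R|$. The sets
$$V'=V\setminus V_0,\qquad C'=C\setminus(C_0\cup R)$$
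therefore have the same size $n'=(1-o(1))n$.

### 4.4 Covering the other vertices

**Lemma 4.4.** $V'$ can be partitioned into $O(n^{4/5})$ paths whose arcs have distinct colours from $C'$. Single vertices count as paths.

*Proof.* Regard each arc in $V'$ with colour in $C'$ as a triple (tail, head, colour). This gives a 3-partite hypergraph with classes of size $n'$, in which two edges share at most one vertex. All degrees lie between $(1-2\varepsilon)n'$ and $n'$.

We first weight the edges so that all weighted degrees equal $n'$. Start with equal weights of total $(n')^2$, and write the weighted degree of $u$ as $n'+\delta(u)$. Then $\|\delta\|_\infty\le3\varepsilon n'$, and $\delta$ sums to zero on each class.

Subtract $\sum_{u\in e}\delta(u)/\deg u$ from the weight of each edge $e$. The total weight is unchanged. The new error at $u$ is $-\sum_{u'}\delta(u')/\deg u'$, summed over the other vertices $u'$ that share an edge with $u$. These include all but $2\varepsilon n'$ vertices of each other class. Comparing with the zero sum of $\delta(u')/n'$ over a whole class, we see that the new error is at most $10\varepsilon\|\delta\|_\infty$. Iterating gives weights $\omega(e)\in[1/2,2]$ with zero error.

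Let $m=\lfloor n^{1/5}\rfloor$, and give the vertices of $V'$ independent uniform labels in $\mathbb Z_m$. Discard all arcs except those along which the label increases by 1. Keep each remaining arc $e$ independently with probability $\omega(e)/2$.

Every degree now has mean $\Delta=n'/(2m)$. With high probability all degrees are $\Delta+O(\Delta^{2/3})$, by Chernoff's bound. For a tail or head, condition on its own label. For a colour, split its arcs into three sets of vertex-disjoint arcs.

By (T2), there is a hypergraph matching of size $n'(1-O(\Delta^{-1/4}))=n'-O(n^{4/5})$. Its arcs form a rainbow union of disjoint paths and cycles, and every cycle has length at least $m$. Delete one arc from each cycle. ∎

### 4.5 Proof of Theorem B

We build a path starting at $v_1$. First pass through all the paths of Lemma 4.4, reaching each one by a connector from (R2) with unvisited tokens and unused colours. This is possible because $np^{20}=n^{0.9}$ is much larger than $n^{4/5}$.

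Let $L$ be the set of colours of $C'\cup R$ still unused. Then
$$1\le|L|\le|R|+O(n^{4/5})\le5\cdot2^r.$$
No colour of $L$ is bad, and this will remain true.

Let $y$ be the current end of the path, and let $c_1\cdots c_j$ be an admissible word of distinct colours from $L$. To *play* this word, choose a move whose pair $(a,b)$ lies in an unopened box and whose tokens are unvisited members of $\mathcal F$. Open that box and choose $(a,b)$ from it. Extend the path by visiting $t_0,\dots,t_j$, along arcs of colours $a,c_1,\dots,c_j$. Replace $c_1,\dots,c_j$ in $L$ by $b$.

While at least $2^i$ boxes at level $i$ are unopened, (R1) gives $\Omega(np^4)$ moves using those boxes. Only $O(np^5)$ tokens are ever visited, and each excludes at most three moves. So $\Omega(np^4)$ moves remain available.

Playing a one-letter word preserves $|L|$. If $L$ contains distinct colours $c,c'$, two plays reduce $|L|$ by one. First play $c'$, choosing $(a,b)$ so that $cb$ is not bad, which excludes at most 30 moves. Then play $cb$.

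Process the levels in the order $i=r,r-1,\dots,0$. We enter level $i$ with $1\le|L|\le5\cdot2^i$. Make $19\cdot2^i+1$ plays using boxes at this level, first reducing $|L|$ to 1 and then keeping it there. Open the remaining $2^i-1$ boxes, choose any pair from each, and add its two colours to $L$. Now $|L|=2^{i+1}-1\le5\cdot2^{i-1}$, as required for the next level. After level 0, every box is open and $|L|=1$.

Suppose our path has visited $k'$ tokens. Outside their links it has $n'+k'$ arcs, one entering each vertex of $V'$ and one entering each visited token. These arcs use all but one of the colours in $C'$, $R$ and the $J$ chosen pairs. Hence $n'+k'=n'+|R|+2J-1$, so $k'=k$.

Apply (P) to the visited tokens and the chosen pairs. The resulting path from $v$ to $v_1$, followed by our path, is a rainbow Hamilton path. ∎

## 5. Proofs of the main theorems

**Proof of Theorem 1.** Put $\beta=\varepsilon/30$ and $\gamma=\beta^2$. If $D$ is $\gamma$-sparse, apply Theorem A with $v=v'$ and join the two paths at $v$.

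Otherwise some $d$-set $X$ spans more than $(1-\beta^2)d^2$ arcs. Let $Y$ consist of the vertices of $X$ that have at least $(1-\beta)d$ in-neighbours and at least $(1-\beta)d$ out-neighbours in $X$. Then
$$s:=d+1-|Y|\quad\text{satisfies}\quad1\le s\le2\beta d+1.$$
Call a colour *rare* if it has fewer than $(1-\beta)d$ arcs in $X$. At most $\beta d$ colours are rare.

Each $y\in Y$ has at least $s$ in-neighbours outside $Y$. The pairs (tail, colour) of these arcs form a matching between $V\setminus Y$ and $C$. By (T4), there are disjoint arcs $z_i\to y_i$, for $i\in[s]$, with different colours and with $z_i\notin Y$, $y_i\in Y$. Reserve their vertices and colours.

We build a rainbow path $P$ backwards from the arc $z_1\to y_1$, in three stages.

1. While $P$ has fewer than $s$ vertices outside $Y$, prepend an arc with a new colour and a new tail $u$. If $u\in Y$, also prepend $z_i\to y_i\leadsto u$, using an unused reserved arc and a link. The link exists because there are at least $(1-2\beta)d^2$ walks of length 3 from $y_i$ to $u$. Only $O(d)$ of them repeat an element, and each unavailable element excludes at most $3d$. Every repetition adds one vertex outside $Y$ and at most five arcs.
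2. Cancel the unused reservations. For each rare colour $c$ not yet on $P$, prepend two arcs with colours $c,a$, in that order along the path. Both added vertices are injective functions of $a$, so we can choose an unused colour $a\ne c$ that makes them new.
3. Prepend one more arc with a new tail and a new colour.

The length $\ell$ of $P$ is at most $5s+2\beta d+1\le13\beta d$, so all these greedy choices are possible.

Put $n=d-\ell$. Since $P$ has at least $s$ vertices outside $Y$,
$$|Y\setminus V(P)|\ge(d+1-s)-(\ell+1-s)=n.\tag{6}$$
Let $X'$ consist of $y_1$ and any $n-1$ vertices of $Y\setminus V(P)$. Consider the digraph on $X'$ formed by the $n$ colours not on $P$. None of these colours is rare, and $|X\setminus X'|=\ell$. So all degrees and colour class sizes are at least $(1-\beta)d-2\ell\ge(1-\varepsilon)n$.

Theorem B gives a rainbow Hamilton path of this digraph starting at $y_1$. Appending it to $P$ gives a rainbow path of length $\ell+n-1=d-1$. ∎

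**Proof of Theorem 2.** Let $D$ be the Cayley digraph of $S$, and let $\Sigma$ be the sum of $S$. Any walk that starts at $u$ and uses each colour once ends at $u+\Sigma$. It suffices to find a rainbow path or cycle of length $d$.

If $D$ is $\gamma$-sparse, apply Theorem A with $v=0$ and $v'=\Sigma$. The missing colour joins the end of the first path to the start of the second. This gives a path if $\Sigma\ne0$ and a cycle if $\Sigma=0$.

Otherwise follow the proof of Theorem 1. If $\Sigma=0$, the missing colour closes the path into a cycle. If $\Sigma\ne0$, choose the first vertex $u$ of $P$ in stage 3 so that $u+\Sigma\notin V(P)$. This excludes at most $\ell$ further choices. By (6), we can also choose $X'$ to avoid $u+\Sigma$. The missing colour then extends the path to the new vertex $u+\Sigma$. ∎
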